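\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\gb}{\overline{g}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\heading}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}

\begin{document}

\begin{center}
\begin{large}
\textbf{The Case of Equality in the Penrose Conjecture}
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip
\small

\noindent\textbf{Abstract.} We prove the rigidity statement of the Penrose Conjecture, in the form posed by Bray and Khuri, in dimensions $3\leq n\leq 7$. The boundary may have any number of components, each weakly future or past trapped, and it is not assumed to be marginal, outermost, or area minimizing. If equality holds, then the region outside the outermost minimal area enclosure is a slice of the Schwarzschild spacetime. The proof takes as input the numerical inequality for future trapped boundaries, which appears in a recent preprint of OpenAI. We also show that the choice between future and past cannot be allowed to vary along a component, even at the cost of the constant: Minkowski space contains closed generalized trapped surfaces.
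\normalsize

\heading{1. Introduction}

In 1973 R. Penrose [25] argued from cosmic censorship that the mass of a spacetime should be bounded below in terms of the area of its black holes. The time symmetric case was settled by Huisken and Ilmanen [19] and by Bray [8]. For general Cauchy data Bray and Khuri [10] introduced a generalized Jang equation, with which they obtained both the inequality and a description of equality in spherical symmetry. Other special cases are treated in [9] and [13], and a nonsharp constant is obtained in [2]. Recently the sharp inequality for a future trapped boundary was established in a preprint of OpenAI [22]. Here we prove the other half of the conjecture of [10], which concerns equality.

The conjecture is the following. Let $(M,g,k)$ be an asymptotically flat 3-dimensional initial data set with the dominant energy condition, whose boundary consists of future or past apparent horizons. If $A$ is the least area needed to enclose $\partial M$, then the mass satisfies
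\begin{equation}
m\geq\sqrt{\frac{A}{16\pi}}.\tag{1.1}
\end{equation}
If equality holds, then the part of $M$ outside the outermost enclosure of area $A$ embeds isometrically into the Schwarzschild spacetime, with $k$ as its second fundamental form.

The closest earlier result is that of [23], a companion to [22]. It gives the Schwarzschild embedding in all dimensions, provided that $\partial M$ is a \emph{future} apparent horizon which is \emph{outermost} and is \emph{its own minimal area enclosure}. It also assumes that $\partial M$ is connected, except in a 3-dimensional version in which $M$ must lie in a complete data set without boundary. The minimizing hypothesis is a serious one. An outermost horizon can have area greater than $16\pi m^{2}$ [7], which is why the enclosure appears in (1.1). Nor can [23] simply be applied to the enclosure, since in general this surface is only $C^{1,1}$ and is not trapped. We remove all of these hypotheses for $n\leq 7$ (Theorem 1).

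As in [23], we regard equality as a constrained minimum and produce a causal Lagrange multiplier, together with a probability measure on the set of minimal area enclosures. This scheme, including the use of normal variations to constrain the measure, is that of [23], and it descends from work of Bartnik [5] and of Huang and Lee [18]. Two further ideas are needed. First, we show that equality forces some minimal area enclosure to be a smooth apparent horizon, and that a maximal such enclosure can take the place of an outermost boundary. Second, the multiplier has the same surface gravity on every component, whether future or past, and this is exactly the surface gravity of the Schwarzschild solution of mass $m$. The maximum principle applied to an identity of Robinson [26] then identifies the data, whatever the number of components. No doubling argument is required, and the rigidity theorems of [23] are not used.

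It is natural to ask whether the time orientation may also change within a component. This leads to the generalized trapped surfaces of [11], for which Carrasco and Mars [12] found small violations of (1.1). We show in $\S 6$ that the failure is complete, since such surfaces exist in Minkowski space (Theorem 2).

\heading{2. Statement of the Main Result}

Let $3\leq n\leq 7$, and let $M$ be a connected orientable $n$-manifold with nonempty compact boundary. The metric $g$ and the symmetric tensor $k$ are smooth up to $\partial M$, and
\begin{equation*}
2\mu=R_{g}+(\Tr k)^{2}-|k|^{2},\qquad J=\dv(k-(\Tr k)g).
\end{equation*}
We call $(M,g,k)$ \emph{admissible} if $\mu\geq|J|$, if $\mu$ is integrable, and if the complement of a compact set is a single coordinate end on which
\begin{equation}
g-\delta=O_{l}(r^{-q}),\qquad k=O_{l-1}(r^{-1-q}),\qquad \tfrac{n-2}{2}<q<n-2.\tag{2.1}
\end{equation}
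The subscript counts derivatives, and $l=2$ for $n\leq 4$ while $l=6$ for $n\geq 5$. With $\omega=|\mathbb{S}^{n-1}|$, the ADM energy and momentum are the limits over coordinate spheres
\begin{equation*}
E=\lim\frac{1}{2(n-1)\omega}\int(g_{ij,j}-g_{jj,i})\frac{x^{i}}{r},\qquad
P_{i}=\lim\frac{1}{(n-1)\omega}\int(k_{ij}-(\Tr k)g_{ij})\frac{x^{j}}{r},
\end{equation*}
and $m=\sqrt{E^{2}-|P|^{2}}$. The unit normal $\nu$ of a hypersurface $S$ points toward infinity, so that on $\partial M$ it points into $M$. We write $H=\dv_{S}\nu$ and $\theta_{\pm}=H\pm\Tr_{S}k$. In a spacetime our convention is $k=\langle\nabla\nn,\cdot\rangle$, where $\nn$ is the future unit normal.

An \emph{enclosure} is the boundary of a closed connected domain in $M$ which contains a neighborhood of infinity. Any part of it lying on $\partial M$ is counted. Let $A$ be the infimum of the areas of smooth enclosures. We use the standard theory of this obstacle problem for $n\leq 7$ ([19, Theorem 1.3], see also [23]). The number $A$ is positive and is attained. Every minimizer is $C^{1,1}$, and is smooth and minimal away from $\partial M$. The set $\MM$ of minimizers is compact in the $C^{1}$ topology, and minimizers for the metrics $g+th$ considered below subconverge in $C^{1}$ to members of $\MM$ as $t\rightarrow 0$. The union of the regions enclosed by two minimizers is again bounded by a minimizer. Hence there is an outermost minimizer, and two minimizers are tangent wherever they meet.\medskip

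\textbf{Theorem 1.} \textit{Let $(M,g,k)$ be admissible, and suppose that each component of $\partial M$ satisfies either $\theta_{+}\leq 0$ or $\theta_{-}\leq 0$. Then $E>|P|$ and}
\begin{equation}
m\geq\frac{1}{2}\left(\frac{A}{\omega}\right)^{\frac{n-2}{n-1}}.\tag{2.2}
\end{equation}
\textit{If equality holds, then some $S\in\MM$ is a smooth sphere whose closed exterior embeds isometrically, with second fundamental form $k$, into the Schwarzschild spacetime of mass $m$. The embedding takes $S$ into the horizon and the open exterior into the static region. In particular, the region outside the outermost minimal area enclosure admits such an isometric embedding.}\medskip

\textbf{Remark.} \textit{The proof shows that either $S=\partial M$, or $S$ lies in the interior and has $\theta_{+}=\theta_{-}=0$. Thus if no apparent horizon in the interior encloses $\partial M$, equality forces $\partial M$ to be connected and area minimizing, and all of $M$ embeds.}\medskip

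Theorem 1 depends on the preprint [22] through the following statement only.\medskip

\textbf{Theorem A} ([22, $\S 1.1$])\textbf{.} \textit{If $(M,g,k)$ is admissible and $\theta_{+}\leq 0$ on all of $\partial M$, then $E>|P|$ and (2.2) holds.}\medskip

The new content of Theorem 1 is the case of equality. That the signs may be chosen independently in the numerical inequality is stated for $n\geq 4$ in [24], and we claim no priority on this point. Since we need it for the class (2.1), and in dimension three, we begin by deriving it from Theorem A.

\heading{3. Horizons of Both Time Orientations}

Under the change $(\widetilde{g},\widetilde{k})=(e^{2f}g,e^{f}k)$ we have
\begin{equation}
\begin{gathered}
e^{2f}\widetilde{\mu}=\mu-(n-1)\Delta f-\tfrac{(n-1)(n-2)}{2}|\nabla f|^{2},\\
e^{f}\widetilde{J}=J+(n-1)k(\nabla f,\cdot),\qquad
e^{f}\widetilde{\theta}_{\pm}=\theta_{\pm}+(n-1)\partial_{\nu}f.
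\end{gathered}\tag{3.1}
\end{equation}
Fix $0<q'<\min\{1,2q+2-n\}$, so that $q'<q$, and fix a smooth function $\rho>0$ equal to $r^{-n-q'}$ near infinity. Let $z_{0}>0$ be the decaying solution of $-\Delta z_{0}=\rho$ with $\partial_{\nu}z_{0}=-1$. The barrier $r^{2-n}-r^{2-n-q'}$ and Schauder estimates give $z_{0}=O_{l}(r^{2-n})$. Since $|k|^{2}=O(\rho)$, we may choose $\Lambda>0$ with $|k|^{2}\leq 2\Lambda\rho$. The function $z=C(1-e^{-\Lambda z_{0}})$ satisfies
\begin{equation*}
-\Delta z-|k||\nabla z|=C\Lambda e^{-\Lambda z_{0}}(\rho+\Lambda|\nabla z_{0}|^{2}-|k||\nabla z_{0}|)\geq\rho,\qquad\partial_{\nu}z\leq-1,
\end{equation*}
if $C$ is large. Moreover $\Delta z$ and $|\nabla z|^{2}$ are $O(\rho)$. Taking $f=\varepsilon z$ with $\varepsilon\geq 0$ small, we obtain
\begin{equation}
\begin{gathered}
e^{2f}(\widetilde{\mu}-|\widetilde{J}|_{\widetilde{g}})\geq\mu-|J|+\varepsilon\rho,\qquad
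e^{f}\widetilde{\theta}_{\pm}\leq\theta_{\pm}-\varepsilon,\\
\widetilde{E}=E+c_{0}\varepsilon,\qquad\widetilde{P}=P,\qquad\widetilde{A}\geq A,
\end{gathered}\tag{3.2}
\end{equation}
where $c_{0}=-\omega^{-1}\lim\int\partial_{r}z$. As $n-1>1$ there is room to spare. Therefore (3.2) also holds, with the same $z$ and $c_{0}$, when $(g,k)$ is replaced by $(g+th,k+tp)$ with $h=O_{2}(r^{2-n})$, $p=O_{1}(r^{1-n})$, and $t$ small.

A closed hypersurface with $\theta_{-}=0$ is \emph{stable} if the linearization of $\theta_{-}$ in the direction $\nu$ has nonnegative principal eigenvalue. The next result turns a stable past horizon into a future trapped boundary. It is a spacelike version of a construction of Engelhardt and Wall [15], who attach a stationary null hypersurface to such a horizon. The proof is given in Appendix A.\medskip

\textbf{Proposition 1.} \textit{Suppose that $\mu>|J|$, and that $\Sigma$ is a stable component of $\partial M$ with $\theta_{-}=0$. For each $\varepsilon>0$ there are data $(g',k')$ on $M$, equal to $(g,k)$ outside an arbitrarily small neighborhood of $\Sigma$, such that $\mu'\geq|J'|$, $g'\geq(1-\varepsilon)g$, and $\theta_{+}'<0$ on $\Sigma$.}\medskip

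\textit{Proof of (2.2).} By (3.2) we may assume that $\mu>|J|$, and that $\partial M$ is a disjoint union $S_{+}\cup S_{-}$ of components with $\theta_{\pm}<0$ on $S_{\pm}$. We may also assume that $S_{-}\neq\emptyset$. Large coordinate spheres have $\theta_{-}>0$. So does $S_{+}$ with respect to the normal $-\nu$, because reversing the normal changes $\theta_{-}$ into $-\theta_{+}$. Thus $S_{-}$ is a strict inner barrier for the equation $\theta_{-}=0$, while $S_{+}$ and a large sphere form a strict outer barrier. By [4] for $n=3$ and [14] for $n\leq 7$, there is an outermost smooth embedded solution $\Sigma$ between such barriers, and it is stable.

Let $M'$ be the closure of the unbounded component of $M-\Sigma$. Its boundary consists of components of $S_{+}$ and of $\Sigma$. Every enclosure in $M'$ is an enclosure in $M$, so it has area at least $A$. Apply Proposition 1 at each component of $\Sigma$ in $\partial M'$, then apply Theorem A, and let $\varepsilon\rightarrow 0$. Since the right-hand side of (2.2) is positive, $E>|P|$ persists in the limit. Q.E.D.

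\heading{4. A Causal Multiplier in the Case of Equality}

From now on we assume equality in (2.2), and set
\begin{equation}
r_{0}=(2m)^{\frac{1}{n-2}},\qquad\kappa=\frac{n-2}{2r_{0}},\qquad\text{so that}\quad A=\omega r_{0}^{n-1}.\tag{4.1}
\end{equation}
The derivative of the right-hand side of (2.2) with respect to $A$ is then $\kappa/((n-1)\omega)$. Choose a locally constant sign $\sigma$ on $\partial M$ such that $\theta:=H+\sigma\Tr_{\partial M}k\leq 0$.

Let $\mathbb{V}=\mathbb{R}\nn\oplus TM$, with the Lorentzian metric and the connection which it has when $(M,g,k)$ is a hypersurface in a spacetime. Define the covector $\CC=(\mu,J)$ by $\CC(N\nn+Y)=N\mu+J(Y)$. The dominant energy condition says that $\CC$ is nonnegative on future causal vectors.

Let $\mathcal{V}$ be the space of variations $(h,p)$ spanned by the smooth compactly supported ones, which need not vanish on $\partial M$, and by $n+1$ further variations supported in the end. Near infinity these are $(r^{2-n}\delta,0)$ and the pairs $(0,p)$ with
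\begin{equation*}
p-(\Tr_{\delta}p)\delta=\mathcal{L}_{Z}\delta-(\dv_{\delta}Z)\delta,\qquad Z=r^{2-n}\partial_{x^{i}}.
\end{equation*}
They solve the flat linearized constraints near infinity, and they produce every value of $(\dot{E},\dot{P})$. Here a dot denotes the derivative at $t=0$ along $(g_{t},k_{t})=(g+th,k+tp)$. We identify $(TM,g_{t})$ with $(TM,g)$ by the isometry $(g^{-1}g_{t})^{1/2}$. Then by (2.1),
\begin{equation}
\CC_{t}=\CC+t\dot{\CC}+O(t^{2}\rho),\qquad\dot{\CC}=O(r^{-n-q})=o(\rho).\tag{4.2}
\end{equation}

\textbf{Lemma 1.} \textit{There are a future causal $\mathbb{V}$-valued measure $\xi$ on $M$, a measure $\beta\geq 0$ on $\partial M$, and a probability measure $\Pi$ on $\MM$, such that $\CC(d\xi)=0$, $\theta\,d\beta=0$, and for all $(h,p)\in\mathcal{V}$,}
\begin{equation}
\int_{M}\dot{\CC}(d\xi)-\int_{\partial M}\dot{\theta}\,d\beta+\frac{\kappa}{2}\int_{\MM}\left(\int_{S}\Tr_{S}h\right)d\Pi(S)=(n-1)\omega\,\dot{m}.\tag{4.3}
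\end{equation}

\textit{Proof.} Consider the Banach space of triples $(\Phi,\Theta,a)$, in which $\Phi=(\Phi_{0},\Phi')$ is a continuous section of $\mathbb{V}^{*}$ with $\Phi/\rho\rightarrow 0$, $\Theta\in C(\partial M)$, and $a\in C(\MM)$. Put
\begin{equation*}
\mathfrak{v}(\Phi,\Theta)=\max\left\{0,\ \sup_{M}\rho^{-1}(|\Phi'|-\Phi_{0}),\ \sup_{\partial M}\Theta\right\}.
\end{equation*}
Let $\mathcal{W}$ be the linear subspace of triples of the form
\begin{equation*}
\Phi=\dot{\CC}+f_{1}\CC,\qquad\Theta=\dot{\theta}+f_{2}\theta,\qquad a(S)=\frac{\kappa}{2}\int_{S}\Tr_{S}h-(n-1)\omega\,\dot{m},
\end{equation*}
where $(h,p)\in\mathcal{V}$, $f_{1}\in C_{c}(M)$, and $f_{2}\in C(\partial M)$. We claim that for some constant $C_{0}>0$,
\begin{equation}
\min_{\MM}a\leq C_{0}\,\mathfrak{v}(\Phi,\Theta)\qquad\text{on }\mathcal{W}.\tag{4.4}
\end{equation}
By (4.2) we have $\CC_{t}=(1-tf_{1})\CC+t\Phi+O(t^{2}\rho)$, and similarly for $\theta_{t}$. So for small $t>0$ we have $\mu_{t}-|J_{t}|\geq-\varepsilon\rho$ and $\theta_{t}\leq\varepsilon$, where $\varepsilon=t\mathfrak{v}+O(t^{2})$. The conformal change (3.2) restores the hypotheses of (2.2). It does not decrease $A$, and it increases the mass by $(c_{0}E/m)t\mathfrak{v}+o(t)$. On the other hand, a minimizer $S_{t}$ for $g_{t}$ has $g$-area at least $A$, and the $S_{t}$ subconverge to members of $\MM$. Hence
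\begin{equation*}
A(g_{t})\geq A+\frac{t}{2}\min_{S\in\MM}\int_{S}\Tr_{S}h+o(t).
\end{equation*}
Since equality holds at $t=0$, the terms of first order in (2.2) give (4.4) with $C_{0}=(n-1)\omega c_{0}E/m$.

The functional $C_{0}\mathfrak{v}-\min a$ is sublinear, continuous, and nonnegative on $\mathcal{W}$. By the Hahn-Banach theorem it dominates a linear functional which vanishes on $\mathcal{W}$. Write the latter as $-\int\Phi(d\xi)+\int\Theta\,d\beta-\int a\,d\Pi$. It is nonpositive when $\Phi_{0}\geq|\Phi'|$, $\Theta\leq 0$, and $a\geq 0$, which gives the signs of the three measures. Taking $a=\pm 1$ shows that $\Pi$ has mass one. Varying $f_{1}$, $f_{2}$, and $(h,p)$ separately gives the three identities. Q.E.D.\medskip

Let $\MM_{0}$ be the closed set of those $S\in\MM$ for which $\Tr_{S}k=0$ on $S-\partial M$.\medskip

\textbf{Lemma 2.} \textit{The measure $\Pi$ is concentrated on $\MM_{0}$. Each component of a member of $\MM_{0}$ is either a component of $\partial M$, or a smooth hypersurface in the interior with $\theta_{+}=\theta_{-}=0$.}\medskip

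\textit{Proof.} In Appendix B we apply (4.3) to variations which move the slice in time, and find that
\begin{equation}
\int_{\MM}\left(\int_{S}u\,\Tr_{S}k\right)d\Pi(S)=0\qquad\text{for all }u\in C_{c}^{\infty}(M-\partial M).\tag{4.5}
\end{equation}
Since minimizers are tangent where they meet, the value of $\Tr_{S}k$ at a point does not depend on the minimizer through that point. Thus (4.5) says that this function vanishes almost everywhere in the interior with respect to the measure $\int dA_{S}\,d\Pi(S)$. The first assertion follows.

Now suppose that $S\in\MM_{0}$ touches $\partial M$. Near a point of contact, write $S$ as the graph of a $C^{1,1}$ function $u\geq 0$ over $\partial M$. Let $\theta[u]$ be its expansion, formed with the sign $\sigma$ of that component. Where $u>0$ we have $\theta[u]=0\geq\theta[0]$, and almost everywhere on $\{u=0\}$ we have $\theta[u]=\theta[0]$. Therefore $u$ is a nonnegative strong supersolution of a linear elliptic equation with bounded coefficients. By the strong maximum principle $u\equiv 0$. The contact set is thus open and closed, so any component of $S$ which touches $\partial M$ is a component of $\partial M$. The other components are smooth, with $H=\Tr_{S}k=0$. Q.E.D.\medskip

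In particular $\MM_{0}$ is nonempty. Choose $S\in\MM_{0}$ enclosing the largest volume, and \emph{replace $M$ by the closed exterior of $S$}. By Lemma 2 the new data satisfy the hypotheses of Theorem 1. They have the same $m$ and $A$, so equality still holds. Again by Lemma 2, each member of the new $\MM_{0}$ belongs to the old one, and so by maximality it is $S$. We now apply Lemmas 1 and 2 to the new data. This time $\Pi$ is the unit mass at $\partial M$, and $|\partial M|=A$.\medskip

\textbf{Proposition 2.} \textit{The measure $\xi$ has a density $N\nn+Y$ which is smooth up to $\partial M$, with $N\geq|Y|$ and with $N>0$ in the interior. Let $X=\nabla N+k(Y,\cdot)$. Then}
\begin{gather}
\nabla_{(i}Y_{j)}=-Nk_{ij},\qquad\dv X=0\qquad\text{\textit{in} }M,\tag{4.6}\\
Y=\sigma N\nu,\qquad X(\nu)=\kappa\qquad\text{\textit{on} }\partial M,\tag{4.7}\\
(N,Y)=m^{-1}(E,-P)+O_{2}(r^{-q}).\tag{4.8}
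\end{gather}

\textit{Proof.} Let $\varpi=p-(\Tr p)g$. For variations with $h=0$ we have
\begin{equation}
\dot{\CC}=(-\langle k,\varpi\rangle,\dv\varpi),\qquad\dot{\theta}=-\sigma\varpi(\nu,\nu).\tag{4.9}
\end{equation}
Taking $p$ supported in the interior, (4.3) gives the first equation of (4.6) in the sense of distributions. Taking $h$ supported in the interior gives an equation for $\nabla^{2}N-(\Delta N)g$. After removing the trace from the latter and differentiating the former, we obtain
\begin{equation}
\begin{aligned}
\nabla^{2}N&=(\mathrm{Ric}+k*k)N+\nabla k*Y+k*\nabla Y,\\
\nabla^{2}Y&=\mathrm{Riem}*Y+N*\nabla k+k*\nabla N,
\end{aligned}\tag{4.10}
\end{equation}
where $*$ denotes contractions. The traces of these equations form an elliptic system, so $(N,Y)$ is smooth in the interior. Along any curve, (4.10) is a linear ODE for the 1-jet of $(N,Y)$ whose coefficients are smooth up to $\partial M$. Hence $(N,Y)$ extends smoothly to $\partial M$.

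Next take $(h,p)=(2fg,fk)$ with $f$ of compact support. By (3.1) and the first two identities of Lemma 1, (4.3) becomes
\begin{equation}
\int_{M}(-\Delta f,k(\nabla f,\cdot))(d\xi)-\int_{\partial M}\partial_{\nu}f\,d\beta+\kappa\int_{\partial M}f=0.\tag{4.11}
\end{equation}
Let $s$ be the distance to $\partial M$, and let $f$ be $s^{2}$ cut off at $s=\varepsilon$. Then $\Delta f$ is uniformly bounded and equals $2$ on $\partial M$. Letting $\varepsilon\rightarrow 0$ shows that the $\nn$-component of $\xi$ gives no mass to $\partial M$. By causality neither does $\xi$. We may now integrate by parts in (4.11) to find
\begin{equation*}
-\int_{M}f\,\dv X+\int_{\partial M}f(\kappa-X(\nu))+\int_{\partial M}\partial_{\nu}f\,(N\,dA-d\beta)=0.
\end{equation*}
Thus $\dv X=0$, $X(\nu)=\kappa$, and $d\beta=N\,dA$. If we use (4.9) with $p$ arbitrary on $\partial M$, the boundary terms give $\varpi(Y-\sigma N\nu,\nu)=0$. This completes (4.7).

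If $N$ vanished at an interior point, then $N\geq|Y|$ would force the whole 1-jet to vanish there. It would then vanish everywhere, contrary to $X(\nu)=\kappa$.

For the asymptotics we argue as in [6]. By (4.10) the components of $\xi$ satisfy
\begin{equation*}
|\partial^{2}\xi|\leq C(r^{-2-q}|\xi|+r^{-1-q}|\partial\xi|).
\end{equation*}
Gronwall's inequality along rays bounds $|\partial\xi|+r^{-1}|\xi|$. Hence $\partial\xi$ converges to a constant matrix at the rate $r^{-q}$. This matrix is zero, since $N\geq|Y|$ and a nonnegative linear function vanishes. If $\partial\xi=O(r^{-b})$ with $0<b<1$, the displayed inequality improves this to $O(r^{-b-q})$. After finitely many steps $\xi$ is bounded, and then $(N,Y)=(N_{\infty},Y_{\infty})+O_{2}(r^{-q})$.

Finally use the $n+1$ variations supported in the end, and integrate by parts in (4.3). The interior terms vanish by the equations already obtained. The terms on large spheres which survive in the limit are the ADM integrals, so that
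\begin{equation*}
N_{\infty}\dot{E}+Y_{\infty}\cdot\dot{P}=\dot{m}=m^{-1}(E\dot{E}-P\cdot\dot{P}).
\end{equation*}
This proves (4.8). Q.E.D.

\heading{5. Proof of the Rigidity Statement}

Set
\begin{equation*}
\lambda=N^{2}-|Y|^{2}\geq 0,\qquad B_{ij}=\nabla_{[i}Y_{j]},\qquad w=|X|^{2}-\tfrac{1}{2}|B|^{2}.
\end{equation*}
These quantities are smooth on $M$. We have $\lambda=0$ on $\partial M$, and $\lambda\rightarrow 1$ at infinity. In the interior define the nonnegative tensor and the operator
\begin{equation*}
\gb^{\,ij}=g^{ij}-N^{-2}Y^{i}Y^{j},\qquad\Box u=N^{-1}\nabla_{i}(N\gb^{\,ij}u_{,j}).
\end{equation*}
On the open set $\{\lambda>0\}$ the vector $\xi$ is timelike, so $\CC(\xi)=0$ implies $\CC=0$. There $(N,Y)$ lies in the kernel of the adjoint of the linearized vacuum constraint map. By [21] (see also [6]) the stationary metric
\begin{equation}
\mathbf{g}=-N^{2}dt^{2}+g_{ij}(dx^{i}+Y^{i}dt)(dx^{j}+Y^{j}dt)=-\phi^{2}(dt-\alpha)^{2}+\gb\tag{5.1}
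\end{equation}
is therefore Ricci flat. It induces $(g,k)$ on $t=0$ and has Killing field $\xi=\partial_{t}$. Here
\begin{equation*}
\phi=\sqrt{\lambda},\qquad\alpha=\lambda^{-1}Y^{\flat},\qquad\gb=g+\phi^{2}\alpha\otimes\alpha,\qquad\phi\,dV_{\gb}=N\,dV_{g},
\end{equation*}
and $\gb^{\,ij}$ is the inverse of $\gb$. The spatial and mixed components of $\nabla\xi$ are $B$ and $\pm X$, so $w=-\frac{1}{2}|\nabla\xi|_{\mathbf{g}}^{2}$. With $F=d\alpha$, the Bochner formula for $\xi$ and the mixed Einstein equations read
\begin{equation}
\Box\lambda=4w,\qquad\dv_{\gb}(\phi^{3}F)=0\qquad\text{on }\{\lambda>0\}.\tag{5.2}
\end{equation}
We must allow for the set $\mathcal{Z}$ of interior zeros of $\lambda$. The following estimate for it is related to a maximum principle of Hirsch and Huang [17].\medskip

\textbf{Claim 1.} \textit{We have $w=\kappa^{2}$ on $\partial M$ and $w\leq 0$ on $\mathcal{Z}$. The set $\mathcal{Z}$ is compact, and $|d\log\lambda|_{\gb}$ is square integrable with respect to $dV_{g}$ on the part of $\{\lambda>0\}$ near $\mathcal{Z}$.}\medskip

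\textit{Proof.} Differentiate $Y=\sigma N\nu$ along $\partial M$ and use (4.6). For tangential indices $a,b$ this gives $B_{ab}=0$ and $B_{a\nu}=\sigma X_{a}$. Hence $w=X(\nu)^{2}=\kappa^{2}$ on $\partial M$.

In the interior put $b_{i}=N^{-1}B_{ij}Y^{j}$. Then $b(Y)=0$ and $|b|^{2}\leq\frac{1}{2}|B|^{2}$, and (4.6) gives
\begin{equation}
X=b+\frac{d\lambda}{2N}.\tag{5.3}
\end{equation}
Since $b(Y)=0$ we have $\langle b,d\lambda\rangle_{g}=\gb^{\,ij}b_{i}\lambda_{,j}$, and therefore
\begin{equation}
w\leq|X|^{2}-|b|^{2}\leq N^{-1}|b|\,|d\lambda|_{\gb}+\tfrac{1}{4}N^{-2}|d\lambda|_{g}^{2}.\tag{5.4}
\end{equation}
On $\mathcal{Z}$ we have $d\lambda=0$, so $w\leq 0$. By continuity of $w$ the set $\mathcal{Z}$ stays away from $\partial M$, and so it is compact.

Near $\mathcal{Z}$ we have $|d\lambda|_{g}^{2}\leq C\lambda$, because $\lambda$ is smooth and nonnegative. Thus (5.2) and (5.4) yield $\Box\lambda\leq C(\lambda+|d\lambda|_{\gb})$ where $\lambda>0$. The same inequality holds almost everywhere on $\mathcal{Z}$, where the first two derivatives of $\lambda$ vanish almost everywhere. It follows that $u=\log(\lambda+\varepsilon)$ satisfies
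\begin{equation*}
\Box u\leq C-\tfrac{1}{2}|du|_{\gb}^{2}
\end{equation*}
near $\mathcal{Z}$, with $C$ independent of $\varepsilon$. Multiply by $N$ times the square of a cut-off function and integrate by parts. This bounds $\int|du|_{\gb}^{2}\,dV_{g}$ near $\mathcal{Z}$ uniformly, and we let $\varepsilon\rightarrow 0$. Q.E.D.\medskip

\textbf{Claim 2.} \textit{$F=0$ on $\{\lambda>0\}$.}\medskip

\textit{Proof.} Subtract from $\alpha$ the differential of a function which is supported far out in the end and equals $Y_{\infty}\cdot x$ near infinity. The resulting form $\widetilde{\alpha}$ satisfies $d\widetilde{\alpha}=F$ and $\widetilde{\alpha}=O(r^{-q})$. Moreover $\lambda|\widetilde{\alpha}|_{\gb}^{2}$ is bounded, since $\lambda|\alpha|_{\gb}^{2}=N^{-2}|Y|^{2}\leq 1$. Let $\chi$ be a Lipschitz function with compact support in $\{\lambda>0\}$. Pairing the second equation of (5.2) with $\chi^{2}\widetilde{\alpha}$ and using the Cauchy-Schwarz inequality gives
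\begin{equation}
\int\chi^{2}\phi^{3}|F|_{\gb}^{2}\,dV_{\gb}\leq C\int\lambda|\widetilde{\alpha}|_{\gb}^{2}\,|d\chi|_{\gb}^{2}\,N\,dV_{g}.\tag{5.5}
\end{equation}
We take $\chi$ to be a product of three cut-offs. The first passes from $1$ to $0$ on $R\leq r\leq 2R$, and contributes $O(R^{n-2-2q})$ to the right-hand side. The second passes from $0$ to $1$ on $\varepsilon\leq\lambda\leq 2\varepsilon$ near $\mathcal{Z}$. Its gradient is bounded by $C|d\log\lambda|_{\gb}$ on that set, so its contribution tends to zero by Claim 1. The third is linear in $\log s$ and passes from $0$ to $1$ on $\varepsilon^{2}\leq s\leq\varepsilon$, where $s$ is the distance to $\partial M$. By (4.7),
\begin{equation*}
N|ds|_{\gb}^{2}=N^{-1}(N+\sigma Y(s))(N-\sigma Y(s))\leq 2(N-\sigma Y(s))\leq Cs,
\end{equation*}
so this cut-off contributes $O(|\log\varepsilon|^{-1})$. Let $R\rightarrow\infty$ and $\varepsilon\rightarrow 0$. Q.E.D.\medskip

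The metric (5.1) is therefore static. On the component $\Omega$ of $\{\lambda>0\}$ which contains the end, we have
\begin{equation}
\phi\,\mathrm{Ric}_{\gb}=\overline{\nabla}^{2}\phi,\qquad\Delta_{\gb}\phi=0,\qquad w=\tfrac{1}{4}\Box\phi^{2}=|d\phi|_{\gb}^{2}.\tag{5.6}
\end{equation}
The maximum principle gives $0<\phi<1$. Put
\begin{equation*}
\psi=1-\phi^{2},\qquad\gamma=\frac{2(n-1)}{n-2},\qquad W=\psi^{-\gamma}w.
\end{equation*}

\textbf{Claim 3.} \textit{$W\rightarrow\kappa^{2}$ at infinity.}\medskip

\textit{Proof.} Since $F=0$ we have $B_{ij}=(2\lambda)^{-1}(\lambda_{,i}Y_{j}-\lambda_{,j}Y_{i})$. Inserting this in (5.3) gives $X^{i}=N\phi^{-1}\gb^{\,ij}\phi_{,j}$. So the $\gb$-flux of $\overline{\nabla}\phi$ through a large sphere equals the $g$-flux of $X$. By (4.6) and (4.7) the latter is $\kappa A=(n-2)\omega m$.

By (4.8) there are coordinates $y$, linear in $x$, in which $\gb-\delta$ and $\phi-1$ are $O_{2}(r^{-q})$. The Euclidean Laplacian of $\phi$ in these coordinates is $O(r^{-2-2q})$, and $2+2q>n+q'$. Hence $\phi=1-c|y|^{2-n}+O_{1}(r^{2-n-q'})$, and the flux shows that $c=m$. Thus $W\rightarrow(n-2)^{2}m^{2}(2m)^{-\gamma}=\kappa^{2}$. Q.E.D.\medskip

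By (5.6) and the Bochner formula, $\dv_{\gb}(\phi^{-1}\overline{\nabla}w)=2\phi^{-1}|\overline{\nabla}^{2}\phi|^{2}$. Now expand the divergence of
\begin{equation*}
\phi^{-1}\psi^{2}\overline{\nabla}W=\psi^{2-\gamma}\phi^{-1}\overline{\nabla}w+2\gamma\psi^{1-\gamma}w\overline{\nabla}\phi.
\end{equation*}
The result is Robinson's identity [26] (see [1] for higher dimensions):
\begin{equation}
\dv_{\gb}\left(\frac{\psi^{2}}{\phi}\overline{\nabla}W\right)=\frac{2\psi^{2-\gamma}}{\phi}\left|\overline{\nabla}^{2}\phi+\frac{2\phi}{(n-2)\psi}\left(n\,d\phi\otimes d\phi-w\gb\right)\right|^{2}.\tag{5.7}
\end{equation}
The function $W$ is continuous on $\overline{\Omega}$, and $W\leq\kappa^{2}$ on $\partial\Omega\subset\partial M\cup\mathcal{Z}$ by Claim 1. By Claim 3 and the maximum principle, $u=\kappa^{2}-W$ is a nonnegative supersolution for the operator on the left of (5.7), and it tends to zero at infinity.

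Suppose that $u\not\equiv 0$, so that $u>0$ in $\Omega$. The function $\psi^{-1}$ lies in the kernel of the same operator, and it tends to infinity. So for every $\varepsilon>0$, the function $u+\varepsilon\psi^{-1}$ is bounded below outside a fixed large sphere by the minimum of $u$ on that sphere. Letting $\varepsilon\rightarrow 0$ contradicts $u\rightarrow 0$. We conclude that $W\equiv\kappa^{2}$.

In particular $w>0$ on $\overline{\Omega}$. By Claim 1, $\overline{\Omega}$ does not meet $\mathcal{Z}$, and so $\Omega$ is the whole interior of $M$. Define $\rr$ by $\psi=(r_{0}/\rr)^{n-2}$. Then $W=\kappa^{2}$ says that $|d\rr|_{\gb}=\phi$, so $\rr:\Omega\rightarrow(r_{0},\infty)$ is a proper submersion. Its level sets are spheres, since they are so near infinity. The vanishing of the right-hand side of (5.7) shows that their second fundamental form is $\phi/\rr$ times the induced metric. Therefore
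\begin{equation*}
\gb=\phi^{-2}d\rr^{2}+\rr^{2}g_{0},\qquad\phi^{2}=1-\frac{2m}{\rr^{n-2}},
\end{equation*}
for a fixed metric $g_{0}$ on $\mathbb{S}^{n-1}$. A sectional curvature $K_{0}$ of $g_{0}$ gives the sectional curvature $\rr^{-2}(K_{0}-\phi^{2})$ of $\gb$. This must be $O(\rr^{-2-q})$, so $g_{0}$ is the unit round metric.

As $\Omega$ is simply connected, $\alpha=df$ for some function $f$. Thus $\gb=g+\phi^{2}df^{2}$, which is the form of the Jang metric in [10]. Moreover (5.1) is the Schwarzschild metric of mass $m$ with static time $t-f$. The slice $t=0$ is a graph over the static slice, and it carries the data $(g,k)$. In Appendix C we show that this embedding extends smoothly to $\partial M$, and that $\partial M$ is a single sphere in the horizon. Since $M$ is now the exterior of the surface $S$ chosen in $\S 4$, and the outermost minimal area enclosure encloses $S$, the proof of Theorem 1 is complete.

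\heading{6. Generalized Trapped Surfaces in Minkowski Space}

Following [11], a surface is called generalized trapped if $H\leq|\Tr_{S}k|$. This means that at each point $\theta_{+}\leq 0$ or $\theta_{-}\leq 0$, and so it is the pointwise version of the hypothesis of Theorem 1.\medskip

\textbf{Theorem 2.} \textit{There is a spacelike slice of $\mathbb{R}^{3,1}$, equal to $\{t=0\}$ outside a compact set, which contains an embedded sphere $S$ with $H<|\Tr_{S}k|$ everywhere. The exterior of $S$ has $E=0$, $P=0$, and $A>0$. Hence for generalized trapped boundaries, (1.1) fails with any positive constant.}\medskip

\textit{Proof.} Let $\vartheta$ be the polar angle and let $j$ be a large integer. The function $\cos j\vartheta$ is a polynomial in $\cos\vartheta$, so it is smooth on $\mathbb{S}^{2}$. Let $\chi(r)$ be a cut-off function supported in $(\frac{1}{2},2)$ and equal to one near $r=1$. Define the slice and the surface by
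\begin{equation*}
t=T(x)=12j^{-2}\chi(r)\cos j\vartheta,\qquad S=\left\{r=1+\tfrac{3}{2}j^{-2}\cos 2j\vartheta\right\}.
\end{equation*}
Both graph functions are $O(j^{-1})$ in $C^{1}$ and are bounded in $C^{2}$. Since $g=\delta-dT^{2}$ and $k=(1-|dT|^{2})^{-1/2}\partial^{2}T$, we have
\begin{equation*}
H=2-\tfrac{3}{2}j^{-2}\Delta_{\mathbb{S}^{2}}\cos 2j\vartheta+O(j^{-1}),\qquad\Tr_{S}k=12j^{-2}\Delta_{\mathbb{S}^{2}}\cos j\vartheta+O(j^{-1}).
\end{equation*}
Put $c=\cos j\vartheta$, $s=\sin j\vartheta$, and $Q=c+j^{-1}s\cot\vartheta$. Then
\begin{equation*}
\Delta_{\mathbb{S}^{2}}\cos j\vartheta=-j^{2}Q,\qquad\Delta_{\mathbb{S}^{2}}\cos 2j\vartheta=-4j^{2}(cQ-s^{2}),
\end{equation*}
and therefore
\begin{equation*}
|\Tr_{S}k|-H\geq 6(|Q|+s^{2})-2-O(j^{-1}).
\end{equation*}
By symmetry we may assume that $\vartheta\leq\pi/2$. If $j\vartheta\leq\pi/2$, then both terms of $Q$ are nonnegative and $|Q|\geq c^{2}$. Otherwise $j^{-1}\cot\vartheta\leq 2/\pi$, and $|Q|\geq c^{2}-2/\pi$. In either case $|Q|+s^{2}\geq 1-2/\pi$. Hence $|\Tr_{S}k|-H\geq 4-12/\pi-O(j^{-1})$, which is positive for large $j$. Q.E.D.\medskip

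By [14], $S$ is enclosed by an outer minimizing generalized apparent horizon, that is, a surface with $H=|\Tr k|$. Wald asked whether these exist in Minkowski space. Theorem 2 shows that they do. It is incompatible with the theorem stated in [20], according to which a generalized trapped boundary forces $E>|P|$.

We leave two questions open. The first is whether the rigidity statement of Theorem 1 holds for $n\geq 8$, where minimal area enclosures may be singular. The second concerns a future trapped surface and a past trapped surface which intersect, as they do in the slices of [12]. Applying (1.1) to each bounds the area needed to enclose both by $32\pi m^{2}$. We have not been able to decide whether this can be improved to $16\pi m^{2}$.

\heading{7. Appendix A}

Here we prove Proposition 1. Let $\gamma_{0}$ be the metric of $\Sigma$, let $\mathrm{II}$ be its second fundamental form, and let $\varsigma=k(\nu,\cdot)|_{T\Sigma}$. By [3] the linearization of $\theta_{-}$ is the operator
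\begin{equation*}
-\Delta-2\langle\varsigma,\nabla\rangle+\tfrac{1}{2}R_{\gamma_{0}}-\dv\varsigma-|\varsigma|^{2}-\left(\mu-J(\nu)+\tfrac{1}{2}|\mathrm{II}-k|_{\gamma_{0}}^{2}\right).
\end{equation*}
The term in parentheses is positive. By stability, the operator without this term has a principal eigenvalue $\Lambda_{0}>0$, and so does its adjoint. If $\varphi>0$ is the principal eigenfunction of the adjoint, then $\zeta_{0}=\varsigma-d\log\varphi$ satisfies
\begin{equation}
\tfrac{1}{2}R_{\gamma_{0}}+\dv\zeta_{0}-|\zeta_{0}|^{2}=\Lambda_{0}.\tag{7.1}
\end{equation}

Extend the data smoothly across $\Sigma$, and consider near $\Sigma$ the metric
\begin{equation}
\mathbf{g}=-dt^{2}+g+2tk+t^{2}\mathcal{Q}.\tag{7.2}
\end{equation}
Its Einstein tensor satisfies $G(\nn,\cdot)=\CC$ at $t=0$. The spatial part of $G$ at $t=0$ depends on $\mathcal{Q}$ through the invertible expression $\mathcal{Q}-(\Tr\mathcal{Q})g$, and so it may be prescribed. We choose it so that $G=\mu^{-1}\CC\otimes\CC$ at $t=0$. Since $\mu>|J|$, the tensor $G$ is then positive on pairs of nonzero future causal vectors in a spacetime neighborhood of $\Sigma$.

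Introduce Gaussian null coordinates based on the null hypersurface $\{u=0\}$ which leaves $\Sigma$ in the direction $\nn-\nu$:
\begin{equation}
\mathbf{g}=-4\,du\,dv-8u\,\zeta_{a}dx^{a}dv+O(u^{2})dv^{2}+\gamma_{ab}dx^{a}dx^{b}.\tag{7.3}
\end{equation}
We normalize them so that $L=\partial_{v}=\varphi(\nn-\nu)$ and $\underline{L}=\partial_{u}=\varphi^{-1}(\nn+\nu)$ on $\Sigma=\{u=v=0\}$. On $\{u=0\}$ we have $\zeta=\frac{1}{2}\langle\nabla L,\underline{L}\rangle$, and we put
\begin{gather*}
\chi=\tfrac{1}{2}\partial_{v}\gamma,\qquad\underline{\theta}=\tfrac{1}{2}\Tr_{\gamma}\partial_{u}\gamma,\\
\mathsf{a}=G(L,L),\qquad\mathsf{b}=G(L,\underline{L}),\qquad\mathsf{c}_{a}=G(L,\partial_{x^{a}}).
\end{gather*}
At $v=0$ we have $\Tr\chi=-\varphi\theta_{-}=0$ and $\zeta=\zeta_{0}$. For any metric of the form (7.3) the null structure equations hold on $\{u=0\}$ (see for example [16]):
\begin{equation}
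\begin{aligned}
\partial_{v}\Tr\chi+|\chi|^{2}&=-\mathsf{a},\\
\partial_{v}\zeta+(\Tr\chi)\zeta&=\dv\chi-d\Tr\chi-\mathsf{c},\\
\partial_{v}\underline{\theta}+(\Tr\chi)\underline{\theta}&=-R_{\gamma}-2\,\dv\zeta+2|\zeta|^{2}+\mathsf{b}.
\end{aligned}\tag{7.4}
\end{equation}
The covector $G(L,\cdot)$ is positive on nonzero future causal vectors exactly when
\begin{equation}
\mathsf{a}>0,\qquad\mathsf{a}\mathsf{b}>|\mathsf{c}|_{\gamma}^{2}.\tag{7.5}
\end{equation}

We first prolong the null hypersurface so that it is almost stationary. Fix $v_{1}>0$ with $\underline{\theta}|_{v=0}<2\Lambda_{0}v_{1}$. Write $\gamma=\Omega^{2}\widehat{\gamma}$, where $\widehat{\gamma}$ has the same volume form as $\gamma_{0}$. The first equation of (7.4) becomes
\begin{equation*}
(n-1)\partial_{v}^{2}\Omega+\left(\tfrac{1}{4}|\partial_{v}\widehat{\gamma}|_{\widehat{\gamma}}^{2}+\mathsf{a}\right)\Omega=0,\qquad\Omega|_{v=0}=1,\quad\partial_{v}\Omega|_{v=0}=0.
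\end{equation*}
Let $\eta(v)$ be a cut-off function equal to $1$ for $v\leq\varepsilon_{1}$ and to $0$ for $v\geq 2\varepsilon_{1}$. Replace $\widehat{\gamma}$, $\mathsf{a}$, $\mathsf{b}$, $\mathsf{c}$ by
\begin{equation*}
\widehat{\gamma}\left(\textstyle\int_{0}^{v}\eta\right),\qquad\eta\mathsf{a}+(1-\eta)\varepsilon_{1},\qquad\eta\mathsf{b}+(1-\eta)\varepsilon_{1},\qquad\eta\mathsf{c}.
\end{equation*}
With the old initial values, solve the linear ODEs (7.4) on $[0,v_{1}]$ successively for $\Omega$, $\zeta$, and $\underline{\theta}$. The solution agrees with the old one for $v\leq\varepsilon_{1}$. As $\varepsilon_{1}\rightarrow 0$, the new $\partial_{v}\widehat{\gamma}$, $\mathsf{a}$, $\mathsf{b}$, $\mathsf{c}$ remain bounded and tend to zero in $L^{1}([0,v_{1}],C^{j}(\Sigma))$ for every $j$. Hence, uniformly in $v$ and with all tangential derivatives,
\begin{equation*}
\gamma\rightarrow\gamma_{0},\qquad\zeta\rightarrow\zeta_{0},\qquad\underline{\theta}\rightarrow\underline{\theta}|_{v=0}-2\Lambda_{0}v,
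\end{equation*}
where the last limit uses (7.1). So for small $\varepsilon_{1}$ we have $\underline{\theta}<0$ at $v=v_{1}$. Also (7.5) holds on $[0,v_{1}]$, since it holds strictly at $v=0$.

Now choose a metric of the form (7.3) near $\{u=0,\ 0\leq v\leq v_{1}\}$ which has these values of $\gamma,\zeta,\underline{\theta}$ and equals the old metric for $v\leq\varepsilon_{1}/2$. For example, use the angular part $(1+\frac{2u}{n-1}\underline{\theta})\gamma$ and interpolate with the old metric on $[\varepsilon_{1}/2,\varepsilon_{1}]$. By (7.4) its Einstein tensor satisfies (7.5).

Next we tilt the null hypersurface. Let $\tau=u+\varepsilon_{2}v$, and consider the collar $\{\tau=0,\ 0\leq v\leq v_{1}\}$. Its metric is
\begin{equation*}
(4\varepsilon_{2}+O(\varepsilon_{2}^{2}))dv^{2}+O(\varepsilon_{2})dv\,dx+\gamma_{ab}dx^{a}dx^{b}.
\end{equation*}
For small $\varepsilon_{2}$ this is positive definite and is at least $(1-C\varepsilon_{2})\gamma|_{u=0}$. The normal direction of the collar tends to that of $L$ as $\varepsilon_{2}\rightarrow 0$. So by (7.5) and compactness, the collar satisfies the dominant energy condition. At its boundary $v=v_{1}$, the future null normal on the side of the collar is a positive multiple of $\partial_{u}$. Hence $\theta_{+}<0$ there.

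It remains to join the collar to $M$. Near $\Sigma$ the functions $(t,\tau,x)$ are coordinates, in which $M=\{t=0,\tau\geq 0\}$ and the collar is $\{\tau=0,t\geq 0\}$. Round off the corner in the $(t,\tau)$-plane by a monotone arc within $[0,\varepsilon_{3}]^{2}$. The conormal of the rounded part is a convex combination of $dt$ and $d\tau$, which are timelike with the same orientation. So this part is spacelike, and it satisfies the dominant energy condition by our choice of (7.2).

At $\Sigma$, the differential $dx$ is the orthogonal projection onto $T\Sigma$. Therefore the metric of the collar and of the rounded part is at least $(1-o(1))\gamma_{0}$, where the parameters are chosen small in the order $\varepsilon_{1},\varepsilon_{2},\varepsilon_{3}$. For the same reason, on the strip $\{t=0,\ 0\leq\tau\leq\sqrt{\varepsilon_{3}}\}$ the metric $g$ is within a factor $1+o(1)$ of $c(x)^{2}d\tau^{2}+\gamma_{0}$, for some function $c>0$. Map the new hypersurface diffeomorphically onto $M$ as follows, keeping $x$ fixed. Compress the collar and the rounded part into an arbitrarily thin strip along $\Sigma$. Stretch $\varepsilon_{3}\leq\tau\leq\sqrt{\varepsilon_{3}}$ by a factor $1+o(1)$ to fill the gap, and use the identity elsewhere. This map has Lipschitz constant $1+o(1)$. Transporting the induced data to $M$ proves Proposition 1.

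\heading{8. Appendix B}

Here we prove (4.5). Given a smooth symmetric tensor $\mathcal{S}$, choose a metric (7.2) near the support of $u$ whose Einstein tensor has spatial part $\mathcal{S}$ at $t=0$. Let $(h,p)$ be the derivative at $\varepsilon=0$ of the data induced on the graphs $t=\varepsilon u$. Then $h=2uk$ and $\dot{\theta}=\dot{m}=0$. By (4.3) it suffices to find a sequence of tensors $\mathcal{S}$ along which $\int\dot{\CC}(d\xi)\rightarrow 0$.

On each graph, $\CC$ is given by the components of $G(\nn,\cdot)$ in an adapted orthonormal frame. The derivative of $\nn$ is $\nabla u$, and that of the frame is a skew endomorphism $\mathcal{O}$ of $\mathbb{V}$ which does not depend on $\mathcal{S}$. The contracted Bianchi identity expresses $(\nabla_{\nn}G)(\nn,\cdot)$ through tangential derivatives, and we obtain
\begin{equation}
\dot{\CC}=u\sum_{i=1}^{n}(\nabla_{e_{i}}G)(e_{i},\cdot)+G(\nabla u,\cdot)+\CC\circ\mathcal{O}.\tag{8.1}
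\end{equation}
Take $\mathcal{S}_{j}=(\mu+j^{-1})^{-1}J\otimes J$. As $|J|\leq\mu$, these tensors are bounded in $C^{1}$ on the support of $u$. So the expressions (8.1) are uniformly bounded.

At an interior point where $\mu=0$, the energy condition forces $\CC$ and $\nabla\CC$ to vanish. Then $\mathcal{S}_{j}$ and $\nabla\mathcal{S}_{j}$ vanish as well, and so does (8.1). Where $\mu>0$, the tensor $G$ converges with its first tangential derivatives to $\mu^{-1}\CC\otimes\CC$. The limit of (8.1) is then a linear combination of $\CC$, $\nabla_{e_{i}}\CC$, and $\CC\circ\mathcal{O}$.

Since $\CC(d\xi)=0$, at $|\xi|$-almost every point with $\mu>0$ the covector $\CC$ is null and the density of $\xi$ is a multiple of its dual vector. At such a point the nonpositive function $\langle\CC,\CC\rangle$ attains its maximum, so $\langle\nabla_{e_{i}}\CC,\CC\rangle=0$. Also $\langle\CC\circ\mathcal{O},\CC\rangle=0$, because $\mathcal{O}$ is skew. Thus the limit of (8.1) annihilates $\xi$ almost everywhere, and dominated convergence gives (4.5).

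\heading{9. Appendix C}

Here we extend the embedding of $\S 5$ to the boundary. In Kruskal coordinates the static region is $\{U>0,V>0\}$, and
\begin{equation*}
\mathbf{g}=\Psi(\rr)\,dU\,dV+\rr^{2}g_{0},\qquad UV=I(\rr),\qquad\xi=\kappa(V\partial_{V}-U\partial_{U}).
\end{equation*}
The functions $\Psi>0$ and $I$ are smooth across $r_{0}$, with $I(r_{0})=0$ and $I'>0$. Over the interior of $M$, the spacetime tangent bundle is $\mathbb{V}$.

The tensors $\xi$ and $\nabla\xi$ are expressed through $N,Y,X,B$, so they are smooth up to $\partial M$. The same is then true of $\rr$, which is a smooth function of $\lambda=-\langle\xi,\xi\rangle$, and of its spacetime differential. It is true of $U\,dV$ and $V\,dU$, whose sum is $I'd\rr$ and whose difference is a smooth multiple of $\xi^{\flat}$. It is also true of $g_{0}$, because $w>0$ on $M$ and $w^{-1}(\nabla\xi)^{2}$ is the projection onto the $(U,V)$-plane.

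Let $x$ be any coordinate function of $\mathbb{S}^{n-1}\subset\mathbb{R}^{n}$. The spacetime Hessians are
\begin{align*}
\nabla^{2}V&=-\frac{\Psi'}{\Psi I'}(U\,dV)\otimes dV+\rr\langle d\rr,dV\rangle g_{0},\\
\nabla^{2}x&=-xg_{0}-\rr^{-1}(d\rr\otimes dx+dx\otimes d\rr),
\end{align*}
with a similar formula for $U$. Along curves in $M$ these are linear ODEs for the spacetime 1-jets of $U$, $V$, and $x$, whose coefficients are smooth up to $\partial M$. The 1-jets therefore extend smoothly. By continuity the extended map is an isometric immersion with second fundamental form $k$, and it takes $\partial M$ into the horizon $\{UV=0\}$.

At each point of $\partial M$ one of the nonnegative functions $U,V$ vanishes, and so its derivative along $\partial M$ vanishes too. Hence the angular projection is a local isometry from $\partial M$ to the sphere of radius $r_{0}$. Both have area $A$ by (4.1), so this covering has a single sheet. It follows that $\partial M$ is a sphere and that the extended map is injective. Since $\rr\rightarrow\infty$ along the end, the map is also proper, and therefore it is an embedding.

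\heading{References}
\small
\begin{enumerate}
\item V. Agostiniani and L. Mazzieri, \textit{On the geometry of the level sets of bounded static potentials}, Commun. Math. Phys., \textbf{355} (2017), 261-301.

\item B. Allen, E. Bryden, D. Kazaras, and M. Khuri, \textit{Proof of the spacetime Penrose inequality with suboptimal constant in the asymptotically flat and asymptotically hyperboloidal regimes}, preprint, 2025.

\item L. Andersson, M. Mars, and W. Simon, \textit{Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes}, Adv. Theor. Math. Phys., \textbf{12} (2008), 853-888.

\item L. Andersson and J. Metzger, \textit{The area of horizons and the trapped region}, Commun. Math. Phys., \textbf{290} (2009), 941-972.

\item R. Bartnik, \textit{Phase space for the Einstein equations}, Comm. Anal. Geom., \textbf{13} (2005), 845-885.

\item R. Beig and P. Chru\'{s}ciel, \textit{Killing vectors in asymptotically flat space-times. I}, J. Math. Phys., \textbf{37} (1996), 1939-1961.

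\item I. Ben-Dov, \textit{The Penrose inequality and apparent horizons}, Phys. Rev. D, \textbf{70} (2004), 124031.

\item H. Bray, \textit{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom., \textbf{59} (2001), 177-267.

\item H. Bray, T. Dolmen, M. Khuri, and D. Schmidt, \textit{Proof of the Penrose conjecture for maximally parameterized initial data sets}, preprint, arXiv:2610.20559, 2026.

\item H. Bray and M. Khuri, \textit{A Jang equation approach to the Penrose inequality}, Discrete Contin. Dyn. Syst., \textbf{27} (2010), 741-766.

\item H. Bray and M. Khuri, \textit{P.d.e.'s which imply the Penrose conjecture}, Asian J. Math., \textbf{15} (2011), 557-610.

\item A. Carrasco and M. Mars, \textit{A counterexample to a recent version of the Penrose conjecture}, Class. Q. Grav., \textbf{27} (2010), 062001.

\item C. Dong, \textit{The Penrose conjecture for initial data sets satisfying a 2-convexity condition}, preprint, arXiv:2607.20741, 2026.

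\item M. Eichmair, \textit{Existence, regularity, and properties of generalized apparent horizons}, Commun. Math. Phys., \textbf{294} (2010), 745-760.

\item N. Engelhardt and A. Wall, \textit{Coarse graining holographic black holes}, J. High Energy Phys. (2019), no. 5, 160.

\item E. Gourgoulhon and J. L. Jaramillo, \textit{A 3+1 perspective on null hypersurfaces and isolated horizons}, Phys. Rep., \textbf{423} (2006), 159-294.

\item S. Hirsch and L.-H. Huang, \textit{Monotonicity of causal Killing vectors and geometry of ADM spacetimes}, preprint, 2025.

\item L.-H. Huang and D. Lee, \textit{Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar}, J. Differential Geom., \textbf{126} (2024), 741-800.

\item G. Huisken and T. Ilmanen, \textit{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom., \textbf{59} (2001), 353-437.

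\item M. Khuri, \textit{Nonexistence of generalized apparent horizons in Minkowski space}, Class. Q. Grav., \textbf{26} (2009), 078001.

\item V. Moncrief, \textit{Spacetime symmetries and linearization stability of the Einstein equations. I}, J. Math. Phys., \textbf{16} (1975), 493-498.

\item OpenAI, \textit{The spacetime Penrose inequality and enclosing area}, preprint, github.com/openai/math, September 2026.

\item OpenAI, \textit{Equality and rigidity in the spacetime Penrose inequality}, preprint, github.com/openai/math, September 2026.

\item OpenAI, \textit{A charged reduction of the spacetime Penrose inequality in spatial dimensions at least four}, preprint, github.com/openai/math, October 2026.

\item R. Penrose, \textit{Naked singularities}, Ann. New York Acad. Sci., \textbf{224} (1973), 125-134.

\item D. C. Robinson, \textit{A simple proof of the generalization of Israel's theorem}, Gen. Relativity Gravitation, \textbf{8} (1977), 695-698.
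\end{enumerate}

\end{document}
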